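\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\He}{\mathrm{He}}

\title{Limits of Efficient Robust and Heavy-Tailed Mean Estimation,\\ via Frozen Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under bounded covariance, the filter algorithm estimates a high-dimensional mean from $\epsilon$-corrupted samples with error $O(\sqrt\epsilon)$. With $p>2$ bounded moments the statistically optimal error is $\epsilon^{1-1/p}$. Hopkins and Li (COLT '19) asked whether a polynomial-time algorithm can beat $\sqrt\epsilon$ under such a moment bound, or under resilience.

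Assuming the conjectured sample threshold for detecting Gaussian ``parallel pancakes'', we show that it cannot for any $p<4$, nor under Gaussian-level resilience, with any polynomial number of samples. The filter is therefore optimal in these settings. For general $p$, the exponent of $\epsilon$ is at most $1-1/q$, where $q$ is the largest even integer with $q\le p$. This rules out the optimal rate for every $p$ that is not an even integer. Assuming only the planted clique conjecture, we show that efficient estimation under resilience loses a factor $\epsilon^{-1/4+o(1)}$. We also rule out an efficient version of Lugosi and Mendelson's direction-dependent estimator for heavy-tailed data, where there is no adversary.

All of our reductions freeze a random point set and use it as the population. The case of even $p$ remains open.
\end{abstract}

\section{Introduction}
Estimating a mean in the presence of outliers is the basic problem of high-dimensional robust statistics. When the only assumption is a bound on the covariance, it is well understood. Hopkins, Li and Zhang \cite{HLZ20} showed that a single primitive, spectral sample reweighing, gives optimal error in both of the following settings.
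\begin{itemize}
\item \emph{Robust mean estimation:} An $\epsilon$ fraction of the samples from a distribution $D$ on $\R^d$ is corrupted. If $D$ has covariance $\Sigma\preceq I$, the optimal error is $\Theta(\sqrt\epsilon)$.
\item \emph{Heavy-tailed mean estimation:} There are $n$ uncorrupted samples, and the estimate must be accurate with probability $1-\delta$. The optimal error is of order $\sqrt{\mathrm{Tr}(\Sigma)/n}+\sqrt{\|\Sigma\|\log(1/\delta)/n}$.
\end{itemize}

Exponential-time estimators do better as soon as slightly more is assumed. If every one-dimensional marginal has a bounded $p$-th moment, for any real $p>2$, the robust error drops to $O(\epsilon^{1-1/p})$. More generally, the error is $O(\sigma)$ whenever $D$ is $(\sigma,\epsilon)$-\emph{resilient}, meaning that deleting an $\epsilon$ fraction of its mass moves its mean by at most $\sigma$ \cite{SCV18}. When the covariance is unknown, efficient algorithms with dimension-free error $o(\sqrt\epsilon)$ are known only under further structural assumptions. Hopkins and Li \cite{HL19} asked:
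\begin{quote}
\emph{Question 1: Can a polynomial-time algorithm achieve error $o(\sqrt\epsilon)$ given a bounded $p$-th moment for some $p>2$, or given resilience with $\sigma\ll\sqrt\epsilon$?}
\end{quote}
The usual source of evidence is unavailable here. As \cite{HL19} points out, the optimal rate is attained with polynomially many statistical queries, followed by an exponential-time computation. Hence there is no statistical query lower bound for this problem.

The heavy-tailed setting has a similar gap. If the $L_p$ and $L_2$ norms of all marginals are comparable for some $p>2$, Lugosi and Mendelson \cite{LM24} give an estimator whose error in each direction scales with the standard deviation in that direction. We know of no efficient version.
\begin{quote}
\emph{Question 2: Can a polynomial-time algorithm achieve direction-dependent accuracy for heavy-tailed data?}
\end{quote}

\subsection{Our Results}
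We give conditional negative answers by reductions from two planted problems. The first is to detect \emph{parallel pancakes}: a Gaussian mixture that is standard Gaussian except along one hidden direction, where it matches $m$ Gaussian moments. Efficient detection is believed to need about $d^{(m+1)/2}$ samples (Conjecture~\ref{conj:pp}). Our first result concerns moments.

\begin{theorem}[Informal, see Theorem~\ref{thm:moments}]
Assume the parallel pancakes conjecture. Let $p>2$ and $q=2\lfloor p/2\rfloor$. Every polynomial-time robust mean estimator for distributions with bounded $p$-th moments has error $\Omega_p(\epsilon^{1-1/q})$, for any polynomial sample size. For list-decoding with an $\alpha$ fraction of inliers, the error is $\Omega_p(\alpha^{-1/q})$.
\end{theorem}

For $2<p<4$ the bound is $\Omega(\sqrt\epsilon)$, which the filter attains. So the additional moments are of no use to an efficient algorithm. For every other $p$ that is not an even integer, the bound exceeds the statistical optimum by a power of $1/\epsilon$.

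For resilience we prove two bounds. The first is tight. The second is weaker but rests on the planted clique conjecture alone.

\begin{theorem}[Informal, see Theorems~\ref{thm:res} and~\ref{thm:pc}]
Under the parallel pancakes conjecture, no polynomial-time algorithm achieves error $o(\sqrt\epsilon)$, even if $D$ has bounded covariance and is $(O(\epsilon\sqrt{\log(1/\epsilon)}),\epsilon)$-resilient. Under the planted clique conjecture, for every $\eta>0$, no $\poly(d,1/\epsilon)$-time algorithm achieves error $\sqrt\epsilon$ for all $(\epsilon^{3/4-\eta},\epsilon)$-resilient distributions.
\end{theorem}

The corresponding result of \cite{HL19} assumes a nonstandard ``unique'' variant of the small-set expansion hypothesis. Turning to Question 2, we show that hardness under corruptions carries over to uncorrupted data.

\begin{theorem}[Informal, see Theorem~\ref{thm:heavy}]
Assume the parallel pancakes conjecture, and let $2<p<4$ and $\beta>0$. Under $L_p$--$L_2$ norm equivalence, no polynomial-time estimator has dimension-free Mahalanobis error with probability $1-e^{-\beta n}$, for any polynomial $n\ge d$. In particular, the guarantee of \cite{LM24} is not attainable in polynomial time.
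\end{theorem}

The idea behind these results is elementary. A planted problem is typically hard only up to some number $N$ of samples, while our estimators may ask for far more. We \emph{freeze} the $N$ points and treat the uniform distribution on them as the population. The reduction can then supply as many independent samples as it likes. The price is that the frozen population must itself satisfy the estimator's assumption. For Gaussian points, a bounded $p$-th moment needs $N\approx d^{p/2}$, and $q+1$ matching moments keep the hidden direction hard to find up to $N\approx d^{q/2+1}$. There is room between these two thresholds exactly when $p<q+2$. For planted clique, the points are the entrywise products of pairs of rows of the signed adjacency matrix.

We do not settle Question 1 completely. For even $p$, including $p=4$, our bound equals the statistical optimum and says nothing new. For $p\ge4$ we do not rule out error $o(\sqrt\epsilon)$.

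\subsection{Related work}
Sum-of-squares algorithms achieve error $O(\epsilon^{1-1/q})$ for even $q$ when the $q$-th moment bound has a sum-of-squares proof \cite{HL18,KSS18}. Such proofs exist for all subgaussian \cite{DHPT25a} and all log-concave \cite{Sto26} distributions. For arbitrary distributions with bounded $q$-th moments, Hopkins and Tiegel \cite{HT26} obtain error $d^{1/4-1/(2q)}\epsilon^{1-1/q}$. If the covariance is known to be the identity, the filter itself benefits from higher moments \cite{DKP20}. The covariance is unknown in all of our hard instances.

Under the small-set expansion hypothesis, \emph{certifying} moment bounds or resilience is hard \cite{BBHKSZ12,HL19}. This obstructs particular algorithmic strategies, whereas our reductions are to estimation itself.

Parallel pancakes and the moment-matching method are due to \cite{DKS17}. Moment-matching laws with an outlying component have been used for sample complexity lower bounds in robust estimation with unknown covariance \cite{DKS19,DKKPP22,DHPT25b}, and Lemmas~\ref{lem:match} and~\ref{lem:three} are variants of those constructions. Those bounds concern subgaussian inliers and disappear at a fixed polynomial sample size. What we add is the passage to the frozen population, which removes the restriction on sample size. Planted problems have been used in a related way to show that properties of random matrices are hard to certify \cite{WBP16,BKW20}. Row products of random matrices were studied by Rudelson \cite{Rud12}. General relations between adversarial and heavy-tailed outliers appear in \cite{HLZ20,DKP20,CL24}.

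\subsection{Organization}
Section~\ref{sec:meta} defines a meta-problem on frozen samples and proves it hard. We apply it to bounded moments in Section~\ref{sec:robust} and to resilience in Section~\ref{sec:res}, which also contains the reduction from planted clique. Section~\ref{sec:heavy} treats heavy tails. Technical lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\odot$ for the entrywise product, and $\mu_D$ for the mean of $D$. For a random vector $Z$, let
\[
\|Z\|_{(p)}=\sup_{\|u\|=1}\big(\E|\langle Z,u\rangle|^p\big)^{1/p}.
\]
This is a norm, it increases with $p$, and it bounds $\|\E Z\|$. We say $D$ has \emph{bounded $p$-th moments} if $\|X-\mu_D\|_{(p)}\le1$ for $X\sim D$. Terms written $o(1)$ vanish as $d\to\infty$ with the other parameters fixed.

\begin{definition}[robust and list-decodable estimation]
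A \emph{robust mean estimator} receives i.i.d.\ samples from $(1-\epsilon')D+\epsilon'B$, where $\epsilon'\le\epsilon$ and $B$ is arbitrary. It has error $r$ on a class of distributions if $\|\hat\mu-\mu_D\|\le r$ with probability at least $2/3$ for every $D$ in the class. A \emph{list-decoder} receives samples from $\alpha'D+(1-\alpha')B$ with $\alpha'\ge\alpha$. It outputs a list, which must contain such a $\hat\mu$ with probability at least $2/3$. An algorithm is \emph{efficient} if it runs in randomized time $\poly(d,1/\epsilon)$, or $\poly(d,1/\alpha)$ for a list-decoder.
\end{definition}
This is Huber's model, so the lower bounds also hold against adaptive adversaries.

\begin{definition}[resilience \cite{SCV18}]
$D$ is $(\sigma,\epsilon)$-resilient if $\|\mu_{D'}-\mu_D\|\le\sigma$ for every distribution $D'\le D/(1-\epsilon)$.
\end{definition}

\begin{fact}\label{fact:res}
Let $D$ be uniform on $x_1,\dots,x_N$ and let $\epsilon\le1/2$. Suppose every sum of at most $\lceil\epsilon N\rceil$ of the points has norm at most $\Xi$. Then $D$ is $(4\Xi/N,\epsilon)$-resilient and $\epsilon\|\mu_D\|\le\Xi/N$.
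\end{fact}
\begin{proof}
Any $c\in[0,1]^N$ with $\sum_ic_i=\epsilon N$ is a convex combination of indicators of sets of size at most $\lceil\epsilon N\rceil$. Hence $\|\sum_ic_ix_i\|\le\Xi$. Taking $c_i=\epsilon$ gives the second claim. Any $D'$ as above has weights $(1-c_i)/((1-\epsilon)N)$ for such a $c$, and $\mu_{D'}-\mu_D=\sum_i(\epsilon-c_i)x_i/((1-\epsilon)N)$.
\end{proof}

We will also use the following geometric fact. If $v$ is a unit vector, $b\ne0$, and $\|y-bv\|\le\lambda|b|$ with $\lambda<1$, then $y\neq0$ and
\begin{equation}\label{eq:angle}
|\langle y,v\rangle|\ge\sqrt{1-\lambda^2}\,\|y\|.
\end{equation}

\begin{definition}[parallel pancakes]
A \emph{pancake law} is a finite mixture $A=\sum_c\pi_c\,\N(a_c,s^2)$ on $\R$ with all $\pi_c>0$, $0<s<1$, and $A\ne\N(0,1)$. For a unit vector $v$, let $\Gamma=I-(1-s)vv^\top$. Then $P_{A,v}$ is the law of $a_cv+\Gamma g$, where $c\sim\pi$ and $g\sim\N(0,I_d)$ are independent.
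\end{definition}
Thus $P_{A,v}$ equals $A$ along $v$ and is standard Gaussian on $v^\perp$. The \emph{advantage} of a test is the difference between its acceptance probabilities under two hypotheses.

\begin{conjecture}[parallel pancakes]\label{conj:pp}
Fix a pancake law $A$ whose first $m$ moments equal those of $\N(0,1)$, and fix $\kappa<(m+1)/2$. Let $v$ be a uniformly random unit vector. No randomized polynomial-time test, given $\lceil d^\kappa\rceil$ samples, distinguishes $P_{A,v}$ from $\N(0,I_d)$ with advantage $1/4$ for all large $d$.
\end{conjecture}
This is the usual hardness conjecture for non-Gaussian component analysis. The threshold is supported by lower bounds for statistical queries \cite{DKS17}, low-degree polynomials \cite{BBHLS21} and sum-of-squares \cite{DKPP24}. The lattice algorithms of \cite{ZSWB22,DK22} need extremely thin pancakes, while here $s$ is a positive constant. Whenever we use this conjecture, algorithms are allowed real arithmetic.

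\begin{conjecture}[planted clique]\label{conj:pc}
Fix $\gamma>0$. No randomized polynomial-time test distinguishes $G(M,1/2)$ from the same graph with a clique planted on $\lceil M^{1/2-\gamma}\rceil$ random vertices, with advantage $1/4$ for infinitely many $M$.
\end{conjecture}

\section{The Meta-Problem and a Meta-Reduction}\label{sec:meta}
\begin{definition}[frozen direction recovery]\label{def:meta}
Fix a pancake law $A$ and constants $\kappa>1$ and $\theta>0$. Draw a uniformly random unit vector $v$, and then $N=\lceil d^\kappa\rceil$ points from $P_{A,v}$. Let $\widehat P$ be the uniform distribution on these points.
\begin{itemize}
\item \emph{Input}: Any number of independent samples from $\widehat P$.
\item \emph{Output}: A list of unit vectors, one of which satisfies $|\langle u,v\rangle|\ge\theta$.
\end{itemize}
\end{definition}
Grouping the points by the component that generated them gives $\widehat P=\sum_c\hat\pi_c\widehat P_c$. The next theorem says that each $\widehat P_c$ looks Gaussian up to moment $2\kappa$, and that $v$ is still hard to find.

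\begin{theorem}[freezing]\label{thm:meta}
Let $A$ match the first $m$ moments of $\N(0,1)$, and let $2\le p<2\kappa<m+1$. Fix $\epsilon\in(0,1/2)$.
\begin{enumerate}[(i)]
\item With probability $1-o(1)$, every component $c$ has $\hat\pi_c=\pi_c+o(1)$, and $\widehat P_c$ is the law of $a_cv+\Gamma Z_c$, where $Z=Z_c$ satisfies
\begin{equation}\label{eq:nice}\tag{$\dagger$}
\begin{gathered}
\|Z\|_{(p)}\le2\sqrt p,\qquad\|\E Z\|=o(1),\qquad\|\Cov(Z)-I\|=o(1),\\
Z\text{ is }\big(C_0\,\epsilon\sqrt{\log(1/\epsilon)},\,\epsilon\big)\text{-resilient}.
\end{gathered}
\end{equation}
Here $C_0$ is a universal constant.
\item Under Conjecture~\ref{conj:pp}, no polynomial-time algorithm solves frozen direction recovery with probability at least $1/2$ for all large $d$.
\end{enumerate}
\end{theorem}

Part (i) rests on classical facts about Gaussian matrices, collected in the following lemma and proved in Appendix~\ref{app:gauss}.

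\begin{lemma}[frozen Gaussians]\label{lem:gauss}
Let $p\ge2$ and $N/d^{p/2}\to\infty$. With probability $1-o(1)$, the uniform distribution on $N$ independent standard Gaussian vectors in $\R^d$ satisfies \eqref{eq:nice}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
For (i), component $c$ receives $(\pi_c+o(1))N$ points by the law of large numbers. Given $v$ and the component labels, these points are $a_cv+\Gamma g_i$ with independent standard Gaussians $g_i$. Since $\kappa>p/2$, Lemma~\ref{lem:gauss} applies to each of the finitely many components.

For (ii), suppose such an algorithm exists. We build a test that uses $N+d$ samples. This is fewer than $d^{\kappa'}$ for any fixed $\kappa'\in(\kappa,(m+1)/2)$ and large $d$.

Let $\He_\ell$ be the $\ell$-th Hermite polynomial. The Gaussian is determined by its moments and $A\ne\N(0,1)$, so $h:=\E_{z\sim A}\He_\ell(z)\ne0$ for some $\ell\ge1$. The test runs the algorithm on samples drawn with replacement from the first $N$ points, stopping it at its polynomial time bound. For each $u$ in the resulting list, it uses the other $d$ points $x_1',\dots,x_d'$ to compute
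\[
T(u)=\frac1d\sum_{i=1}^d\He_\ell(\langle x_i',u\rangle).
\]
It accepts if $|T(u)|\ge\theta^\ell|h|/2$ for some $u$.

Condition on $v$ and the list, which are independent of the Gaussian noise and the labels of the last $d$ points. Under $\N(0,I)$ we have $\E T(u)=0$. Under $P_{A,v}$, put $t=\langle u,v\rangle$. Then $\langle x_i',u\rangle$ has the law of $tz+\sqrt{1-t^2}\,\xi$ with independent $z\sim A$ and $\xi\sim\N(0,1)$, so $\E T(u)=t^\ell h$. In both cases every moment of a summand is bounded uniformly in $u$ and $d$. Hence $\E(T(u)-\E T(u))^{2r}=O_r(d^{-r})$ for every integer $r\ge1$.

Choose $r$ so that the list has length $o(d^r)$. By Markov's inequality and a union bound, with probability $1-o(1)$ every $T(u)$ is within $\theta^\ell|h|/4$ of its mean. The test therefore accepts with probability $o(1)$ under $\N(0,I)$, and with probability at least $1/2-o(1)$ under $P_{A,v}$. This contradicts the conjecture.
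\end{proof}

\paragraph{Weaker assumptions} The proof uses the conjecture only for exponents slightly above $p/2$. In particular, any polynomially superlinear sample lower bound for the laws of Lemma~\ref{lem:three} already gives Theorem~\ref{thm:res}.

\section{Estimation under Corruptions}\label{sec:robust}
\begin{theorem}[bounded moments]\label{thm:moments}
Assume Conjecture~\ref{conj:pp}. Let $p>2$ and $q=2\lfloor p/2\rfloor$. There is $c_p>0$ such that the following hold on the class of distributions with bounded $p$-th moments, for all sufficiently small fixed $\epsilon,\alpha>0$.
\begin{enumerate}[(i)]
\item No efficient robust mean estimator has error $c_p\,\epsilon^{1-1/q}$.
\item No efficient list-decoder has error $c_p\,\alpha^{-1/q}$.
\end{enumerate}
\end{theorem}

We need a law that matches $q+1$ Gaussian moments while its outliers pull the mean as far as a $q$-th moment bound allows. A second, rarer outlier on the opposite side cancels the $(q+1)$-st moment and only a fraction of the first. The construction is in Appendix~\ref{app:match}.

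\begin{lemma}[moment matching]\label{lem:match}
For every even $q\ge2$ there are $\lambda_q>0$ and $R\geq1$ with the following property. For all small enough $\epsilon$, put $a=\lambda_q\epsilon^{-1/q}$. There is a finitely supported random variable $Y$ whose first $q+1$ moments equal those of $\N(0,1)$, such that
\[
\Pr(Y=a)=\frac\epsilon4,\qquad\Pr(Y=-2a)=\frac{\epsilon}{4}\cdot2^{-(q+1)},
\]
and all other atoms lie in $[-R,R]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $A$ be the law of $(Y+\xi)/\sqrt2$, where $\xi\sim\N(0,1)$ is independent of $Y$. It is a pancake law with $s=1/\sqrt2$, and it matches $m=q+1$ moments. Since $p<q+2$, we can pick $\kappa$ with $p<2\kappa<m+1$. Condition on the event in Theorem~\ref{thm:meta}(i). Set
\[
K=2R+4\sqrt p,\qquad c_p=\frac{\lambda_q}{24K}.
\]

For (i), let $D$ be $\widehat P$ conditioned on the components that come from atoms in $[-R,R]$. The other two components have total weight at most $\epsilon/2+o(1)$, so $\widehat P$ is an $\epsilon$-contamination of $D$. For $X\sim D$, we have $\|X\|_{(p)}\le R+2\sqrt p$ by \eqref{eq:nice} and $\|\Gamma\|\le1$. Hence $\|X-\mu_D\|_{(p)}\le K$, and $X/K$ has bounded $p$-th moments.

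The two outlying atoms contribute $\frac{\epsilon a}4(1-2^{-q})$ to $\E Y=0$. Therefore $\|\mu_D+bv\|=o(1)$, where
\[
b=\frac{\epsilon a\,(1-2^{-q})}{4\sqrt2\,\Pr(|Y|\le R)}\ \ge\ \frac{\epsilon a}8.
\]
Run the estimator on samples from $\widehat P$ divided by $K$. With probability $2/3$, its output satisfies
\[
\|K\hat\mu-\mu_D\|\le Kc_p\,\epsilon^{1-1/q}=\frac{\epsilon a}{24}\le\frac b3.
\]
Then $\|K\hat\mu+bv\|\le b/2$ for large $d$. By \eqref{eq:angle}, $\hat\mu/\|\hat\mu\|$ solves frozen direction recovery with $\theta=1/2$. The overall success probability is $2/3-o(1)$, which contradicts Theorem~\ref{thm:meta}(ii).

For (ii), put $\epsilon=5\alpha$ and let $D$ be the single component that comes from the atom $a$. Its weight is $\epsilon/4+o(1)\ge\alpha$, and it has bounded $p$-th moments after division by $K$. Its mean is within $o(1)$ of $av/\sqrt2$. The permitted error, multiplied by $K$, is $\lambda_q\alpha^{-1/q}/24\le\sqrt5\,a/24$. This is less than a third of $a/\sqrt2$. By \eqref{eq:angle}, normalizing the nonzero vectors in the list again solves frozen direction recovery with $\theta=1/2$.
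\end{proof}

\paragraph{Tightness} Bounded $p$-th moments imply $\Sigma\preceq I$. So for $2<p<4$, the $O(\sqrt\epsilon)$ guarantee of the filter \cite{HLZ20} matches (i) up to a constant factor.

\section{Estimation under Resilience}\label{sec:res}
\paragraph{A tight bound} For $q=2$ there is an explicit law whose inliers form a single component. We use it here and in Section~\ref{sec:heavy}, and verify it in Appendix~\ref{app:match}.

\begin{lemma}[three atoms]\label{lem:three}
Let $a\ge2$ and $b=a/(2a^2-1)>1/(2a)$. There is a random variable $Y$ on $\{-b,\,a,\,-2a\}$ with $\E Y=0$, $\E Y^2=1$, $\E Y^3=0$, and
\[
0.58/a^2\le\Pr(Y\ne-b)\le0.81/a^2.
\]
\end{lemma}
Let $A_{a,s}$ be the law of $\sqrt{1-s^2}\,Y+s\xi$, with $\xi\sim\N(0,1)$ independent of $Y$. It is a pancake law that matches three moments. Its main component is centered at $-b'$, where $b'=\sqrt{1-s^2}\,b$.

\begin{theorem}[resilience, from pancakes]\label{thm:res}
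Assume Conjecture~\ref{conj:pp} and fix $\epsilon\in(0,1/4]$. No efficient robust mean estimator has error $\sqrt\epsilon/3$ on the class of $(C_0\epsilon\sqrt{\log(1/\epsilon)},\epsilon)$-resilient distributions with covariance $\Sigma\preceq2I$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:meta} to $A_{a,s}$ with $a=\epsilon^{-1/2}$, $s=1/2$, $p=2$ and $\kappa=3/2$. Let $D$ be the main component of $\widehat P$. The other components have weight at most $0.81\epsilon+o(1)\le\epsilon$. By \eqref{eq:nice} and $\|\Gamma\|\le1$, the distribution $D$ lies in the stated class. Moreover $\|\mu_D+b'v\|=o(1)$ and $b'\ge0.43\sqrt\epsilon$. An estimate with error $\sqrt\epsilon/3$ is therefore within $0.8\,b'$ of $-b'v$ for large $d$. By \eqref{eq:angle}, it solves frozen direction recovery with $\theta=0.6$.
\end{proof}

\paragraph{A bound from planted clique} We now use only Conjecture~\ref{conj:pc}. In the next theorem $\epsilon$ is part of the input, and the hard instances have $\epsilon$ slightly below $1/d$.

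\begin{theorem}[resilience, from planted clique]\label{thm:pc}
Assume Conjecture~\ref{conj:pc} and fix $\eta\in(0,1/4)$. No efficient robust mean estimator, given $\sigma$ and $\epsilon$, has error $\sigma\epsilon^{-1/4+\eta}$ on the class of $(\sigma,\epsilon)$-resilient distributions.
\end{theorem}
Both the class and the error scale linearly with $\sigma$. So the theorem also holds for the single choice $\sigma=\epsilon^{3/4-\eta}$, for which the excluded error is $\sqrt\epsilon$.

The rows of the adjacency matrix are too few to serve as the population, because $d$ random points in $\R^d$ are not resilient enough. We use the $d^2$ entrywise products of pairs of rows instead. These products are dependent, and the next lemma shows that small subsets of them still sum like independent vectors. It is proved in Appendix~\ref{app:rows}.

\begin{lemma}[row products]\label{lem:rows}
Let $G,H\in\{\pm1\}^{d\times d}$ be independent and uniform, with rows $G_i$ and $H_j$. For a universal constant $C$, the following hold with probability $1-o(1)$.
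\begin{enumerate}[(i)]
\item For every $t$, every submatrix of $G$ or $H$ with at most $t$ rows and at most $t$ columns has squared spectral norm at most $Ct\log d$.
\item For every $\mathcal S\subseteq[d]\times[d]$,
\[
\Big\|\sum_{(i,j)\in\mathcal S}G_i\odot H_j\Big\|^2\le C\,|\mathcal S|\,(|\mathcal S|+d)\log^3d.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
Put $\gamma=\eta/4$. Take a graph on $M=3d$ vertices and split them into fixed parts $V_1,V_2,V_3$ of size $d$. Let $k$ be half the clique size $\lceil M^{1/2-\gamma}\rceil$, rounded up. In the planted case, with probability $1-o(1)$, the clique meets each $V_r$ in a set $S_r$ with $k/2\le|S_r|\le k$.

Record edges as $+1$ and non-edges as $-1$. For $(i,j)\in V_1\times V_2$, define $x_{ij}\in\{\pm1\}^{V_3}$ as the entrywise product of the rows of $i$ and $j$, restricted to $V_3$. Let $\widehat P$ be uniform on these $d^2$ points, and let $\bar x$ be their mean. Set
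\[
\epsilon=\frac{k^2}{d^2},\qquad\sigma=C_1\,\frac{k\log^{3/2}d}{d^{3/2}},\qquad r=\sigma\epsilon^{-1/4+\eta},
\]
where $C_1$ is a large constant. The test runs the estimator on samples from $\widehat P$ and accepts if $\|\hat\mu-\bar x\|>r$. It runs in polynomial time.

Let $G$ and $H$ be the $V_1\times V_3$ and $V_2\times V_3$ sign matrices before any planting, and assume the conclusions of Lemma~\ref{lem:rows}. Note that $k^2\le d$ for large $d$.
\begin{itemize}
\item \emph{No clique.} By Lemma~\ref{lem:rows}(ii), every sum of at most $k^2$ points has norm $O(k\sqrt d\log^{3/2}d)$. By Fact~\ref{fact:res}, $\widehat P$ is $(\sigma,\epsilon)$-resilient. It is a valid input with no contamination, so the test accepts with probability at most $1/3$.

\item \emph{Planted clique.} Call the pairs in $S_1\times S_2$ outliers. They form a fraction $\epsilon'\in[\epsilon/4,\epsilon]$ of the points. Let $D$ be uniform on the remaining points, and let $\mathcal S$ be a set of at most $k^2$ of the remaining pairs. We bound $\|\sum_{\mathcal S}x_{ij}\|$.

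If neither $i$ nor $j$ is in the clique, then $x_{ij}=G_i\odot H_j$, and Lemma~\ref{lem:rows}(ii) bounds the sum over such pairs. Next consider the pairs with $i\in S_1$ and $j\notin S_2$. Outside the coordinates $S_3$ they still agree with $G_i\odot H_j$, so the same bound covers those coordinates. On $S_3$ we have $x_{ij}=H_j$, so their sum is $\sum_jc_jH_j|_{S_3}$ with $0\le c_j\le k$ and $\sum_jc_j\le k^2$. The vector $c/k$ is a convex combination of indicators of sets of size at most $k$. By Lemma~\ref{lem:rows}(i), this sum has norm at most
\[
k\cdot\sqrt k\cdot\sqrt{Ck\log d}=O\big(k\sqrt{d\log d}\big).
\]
The pairs with $i\notin S_1$ and $j\in S_2$ are symmetric. By Fact~\ref{fact:res}, $D$ is $(\sigma,\epsilon)$-resilient and $\epsilon\|\mu_D\|\le\sigma$.

Every outlier equals $+1$ on $S_3$, so the mean $\mu_{\mathrm{out}}$ of the outliers has norm at least $\sqrt{k/2}$. Therefore
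\[
\|\bar x-\mu_D\|=\epsilon'\,\|\mu_{\mathrm{out}}-\mu_D\|\ge\frac\epsilon4\sqrt{k/2}-\sigma.
\]
We have $\epsilon\sqrt k/\sigma=\Theta(d^{1/4-3\eta/8}/\log^{3/2}d)$, whereas $r/\sigma=O(d^{1/4-7\eta/8})$ and $r\ge\sigma$. So $\|\bar x-\mu_D\|>2r$ for large $d$. With probability at least $2/3$ we have $\|\hat\mu-\mu_D\|\le r$, and then the test accepts.
\end{itemize}
The advantage is $1/3-o(1)$ for all large $M$ divisible by $3$, which contradicts the conjecture.
\end{proof}

\section{Estimation under Heavy-Tails}\label{sec:heavy}
Let $\mathcal H_p$ be the class of distributions with invertible covariance $\Sigma$ such that $\|\Sigma^{-1/2}(X-\mu)\|_{(p)}\le20$. This is $L_p$--$L_2$ norm equivalence with constant $20$. The \emph{Mahalanobis error} of $\hat\mu$ is $\|\Sigma^{-1/2}(\hat\mu-\mu)\|$. The class and the error are both affine invariant.

Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $\Sigma$. For $p>2$, the estimator of \cite{LM24} satisfies, with probability $1-\delta$ and for all unit vectors $u$,
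\[
\langle\hat\mu-\mu,u\rangle\lesssim\sqrt{\frac{u^\top\Sigma u\cdot\log(1/\delta)}n}+\sqrt{\frac1n\sum_{i\ge c\log(1/\delta)}\lambda_i}.
\]
Take $\delta=e^{-\beta n}$ for a small constant $\beta$, and $n>d/(c\beta)$. The second term vanishes, so the Mahalanobis error is $O(\sqrt\beta)$. We show that no efficient algorithm achieves any constant error in this regime.

\begin{theorem}[direction-dependent accuracy]\label{thm:heavy}
Assume Conjecture~\ref{conj:pp}. Fix $p\in(2,4)$ and any $L,\beta,\epsilon>0$.
\begin{enumerate}[(i)]
\item Let $d\le n\le\poly(d)$. No polynomial-time algorithm, given $n$ uncorrupted samples, has Mahalanobis error at most $L$ with probability $1-e^{-\beta n}$ for all $D\in\mathcal H_p$.
\item No efficient robust mean estimator has Mahalanobis error at most $L$ on $\mathcal H_p$.
\end{enumerate}
\end{theorem}

The proof makes the main pancake very thin, so that a small Mahalanobis error reveals $v$. To remove the adversary, we move the outliers into the distribution with a tiny weight. A sample with many outliers is then unlikely, but its probability is still far above $e^{-\beta n}$, so the estimator must handle it.

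\begin{proof}
Let $L'=5L+5$, and let $a$ be a large constant to be fixed below. Put
\[
s=\frac1{8aL'},\qquad\tau=\Big(\frac s{2a}\Big)^p=(16a^2L')^{-p}.
\]
Apply Theorem~\ref{thm:meta} to $A_{a,s}$ with $p<2\kappa<4$. Write $\widehat P=(1-\hat\epsilon)D_0+\hat\epsilon D_1$, where $D_0$ is the main component. By Lemma~\ref{lem:three}, $\tau\le\hat\epsilon\le1/a^2$ for large $d$. Define
\[
D=(1-\tau)D_0+\tau D_1.
\]

\emph{The distribution $D$ lies in $\mathcal H_p$.} For $X\sim D$, let $\widetilde X=\Gamma^{-1}(X+b'v)$. On component $c$ we have $\widetilde X=Z_c+m_cv$. Here $m_c=0$ on the main component, and $|m_c|\le2a/s$ on the other two. Hence
\[
\|\widetilde X\|_{(p)}\le2\sqrt p+\tau^{1/p}\cdot\frac{2a}s\le5.
\]
It follows that $\|\E\widetilde X\|\le5$, $\Cov(\widetilde X)\preceq25I$, and $\|\widetilde X-\E\widetilde X\|_{(p)}\le10$. The main component alone gives $\Cov(\widetilde X)\succeq(1-\tau)(1-o(1))I\succeq I/4$. So $D\in\mathcal H_p$.

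\emph{An accurate estimate reveals $v$.} Suppose $\hat\mu$ has Mahalanobis error at most $L$ for $D$. By affine invariance and the bounds above, $\|\Gamma^{-1}(\hat\mu+b'v)\|\le5L+5=L'$. So the component of $\hat\mu$ orthogonal to $v$ has norm at most $L'$, and $|\langle\hat\mu,v\rangle+b'|\le sL'=1/(8a)$. Since $b'\ge0.49/a$, we get $|\langle\hat\mu,v\rangle|\ge1/(4a)$. Thus $\hat\mu/\|\hat\mu\|$ solves frozen direction recovery with $\theta=1/(8aL')$.

\emph{The estimator succeeds on samples from $\widehat P$.} The likelihood ratio of $\widehat P$ to $D$ is $(1-\hat\epsilon)/(1-\tau)\le1$ at points of $D_0$. It is $\hat\epsilon/\tau\le1/\tau$ at points of $D_1$. By Markov's inequality, with probability at least $0.9$, at most $10n/a^2$ of $n$ samples from $\widehat P$ come from $D_1$. Therefore the probability that the estimator, run on $\widehat P$, has Mahalanobis error more than $L$ for $D$ is at most
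\[
0.1+\tau^{-10n/a^2}e^{-\beta n}=0.1+\exp\Big(n\Big(\frac{10p\log(16a^2L')}{a^2}-\beta\Big)\Big).
\]
For $a$ large enough this is at most $0.1+e^{-\beta n/2}=0.1+o(1)$. This contradicts Theorem~\ref{thm:meta}(ii) and proves (i).

For (ii), also take $a^2\ge1/\epsilon$, so that $\widehat P$ is an $\epsilon$-contamination of $D_0$. The first two steps apply unchanged to $D_0$ in place of $D$.
\end{proof}

\section{Discussion}
Under the parallel pancakes conjecture, an efficient estimator gains nothing from moments beyond the last even one. Below four moments, the spectral algorithms of \cite{HLZ20} are therefore optimal.

The main open problem is the even case. Freezing Gaussian points does not resolve it: at about the sample size where the fourth moments become bounded, they also become certifiably bounded \cite{BBHKSZ12}. It would also be interesting to obtain Theorem~\ref{thm:moments} from planted clique, and to improve the exponent $1/4$ in Theorem~\ref{thm:pc} to $1/2$.

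\appendix
\section{Technical Lemmas and Proofs}\label{app}

\subsection{Frozen Gaussians}\label{app:gauss}
\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $W$ be the $N\times d$ matrix with rows $g_1,\dots,g_N$. Then $\|Z\|_{(p)}=N^{-1/p}\|W\|_{2\to p}$.

We use the Chevet--Gordon inequality (see \cite[Section 8.7]{Ver18}). For bounded sets $S$ and $T$, it states that
\[
\E\sup_{u\in S,\,y\in T}\langle Wu,y\rangle\le w(S)\,\mathrm{rad}(T)+w(T)\,\mathrm{rad}(S),
\]
where $w$ is the Gaussian width and $\mathrm{rad}$ is the largest Euclidean norm. Take $S$ to be the Euclidean unit ball and $T$ the unit ball of the dual of $\ell_p$. Since $p\ge2$, we have $\mathrm{rad}(T)=1$. Also $w(T)\le N^{1/p}\sqrt p$ and $w(S)\le\sqrt d$. The map $W\mapsto\|W\|_{2\to p}$ is $1$-Lipschitz, so by Gaussian concentration, with probability $1-e^{-d/2}$,
\[
\|Z\|_{(p)}\le\sqrt p+2\sqrt d\,N^{-1/p}=\sqrt p+o(1).
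\]

Since $N/d\to\infty$, the mean of $Z$ has expected squared norm $d/N=o(1)$. With probability $1-o(1)$, all singular values of $W$ lie in $\sqrt N\pm2\sqrt d$. This gives the bounds on $\E Z$ and $\Cov(Z)$.

For resilience, a fixed set $S\subseteq[N]$ satisfies $\|\sum_{i\in S}g_i\|\le\sqrt{|S|}(\sqrt d+t)$ with probability at least $1-e^{-t^2/2}$. For large $N$, there are at most $\exp(2\epsilon N\log(e/\epsilon))$ sets of size at most $\lceil\epsilon N\rceil\le2\epsilon N$. Take $t^2=6\epsilon N\log(e/\epsilon)$ and a union bound. With probability $1-o(1)$, all these sums have norm at most
\[
N\sqrt{2\epsilon}\Big(\sqrt{d/N}+\sqrt{6\epsilon\log(e/\epsilon)}\Big)=O\big(N\epsilon\sqrt{\log(1/\epsilon)}\big).
\]
Fact~\ref{fact:res} finishes the proof.
\end{proof}

\subsection{Moment Matching}\label{app:match}
\begin{proof}[Proof of Lemma~\ref{lem:match}]
Let $y_0,\dots,y_{q+1}$ and $\omega_0,\dots,\omega_{q+1}>0$ be the nodes and weights of Gauss--Hermite quadrature for $\N(0,1)$ with $q+2$ nodes. This rule is exact up to degree $2q+3$. Let $R=\max(1,\max_i|y_i|)$, and define the measure
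\[
\nu=\frac\epsilon4\big(\delta_a+2^{-(q+1)}\delta_{-2a}\big).
\]
Take $\epsilon$ small enough that $a>R$. Since $q+1$ is odd, the $(q+1)$-st moment of $\nu$ is zero. For $0\le j\le q$, the $j$-th moment of $\nu$ has absolute value at most $\epsilon a^q/2=\lambda_q^q/2$.

The Vandermonde matrix $(y_i^j)_{0\le i,j\le q+1}$ is invertible and depends only on $q$. So there are numbers $\Delta_i=O_q(\lambda_q^q)$ with $\sum_i\Delta_iy_i^j=\int y^j\,d\nu$ for $0\le j\le q+1$. Choose $\lambda_q$, independently of $\epsilon$, so small that $|\Delta_i|<\omega_i$ for all $i$. Then $\nu+\sum_i(\omega_i-\Delta_i)\delta_{y_i}$ is a nonnegative measure whose moments of orders $0,\dots,q+1$ are Gaussian. Let $Y$ have this law.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
For distinct nodes $y_1,y_2,y_3$, give $y_i$ the weight $(1+y_jy_k)/((y_i-y_j)(y_i-y_k))$, where $\{i,j,k\}=\{1,2,3\}$. By Lagrange interpolation, these weights have total mass $1$, mean $0$ and second moment $1$. For the nodes $-b,a,-2a$ they are
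\[
\frac{2a^2-1}{(a+b)(2a-b)},\qquad\frac{1+2ab}{3a(a+b)},\qquad\frac{1-ab}{3a(2a-b)}.
\]
For $a\ge2$ we have $1/2<ab\le4/7$ and $b\le a/7$, so all three are positive. The second lies in $[\frac7{12a^2},\frac5{7a^2}]$ and the third is at most $\frac7{78a^2}$. This gives the stated bounds on $\Pr(Y\ne-b)$. Finally, expanding $\E(Y-y_1)(Y-y_2)(Y-y_3)=0$ gives
\[
\E Y^3=(y_1+y_2+y_3)+y_1y_2y_3=-a-b+2a^2b=0.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rows}}\label{app:rows}
\begin{proof}
A fixed $t\times t$ matrix of independent signs has spectral norm $O(\sqrt t+x)$ with probability at least $1-2e^{-x^2}$ \cite[Theorem 4.4.5]{Ver18}. Take $x^2=4t\log d$, and a union bound over $t$ and the at most $d^{2t}$ submatrices of that size. Smaller submatrices are contained in these, so this proves (i).

For (ii), call a vector \emph{flat} if it has $m$ nonzero entries, each equal to $\pm m^{-1/2}$, for some $m\in[d]$. For $y\in\R^d$, let $\phi$ be the maximum of $\langle y,u\rangle$ over flat $u$. The $m$-th largest absolute entry of $y$ is at most $\phi/\sqrt m$, so
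\begin{equation}\label{eq:flat}
\|y\|^2\le(1+\log d)\,\phi^2.
\end{equation}
It therefore suffices to bound the sum in flat directions.

Condition on a matrix $H$ satisfying (i), and put $\Lambda=C\log d\ge1$. Fix a flat $u$ with support $U$ of size $m$, and let $F_{ij}=\langle G_i\odot H_j,u\rangle$. For $T\subseteq[d]$ with $|T|\le m$,
\[
\sum_{j\in T}F_{ij}^2=\|Q\,G_{i,U}\|^2,\qquad\text{where }Q=H_{T,U}\,\mathrm{diag}(u_U).
\]
We have $\|Q\|_F^2=|T|$, and $\|Q\|^2\le\Lambda$ by (i). Put $\lambda=1/(4\Lambda)$, and let $g$ be an independent standard Gaussian vector. Using $\cosh x\le e^{x^2/2}$, and then $(1-2x)^{-1/2}\le e^{2x}$ for $0\le x\le1/4$, we get
\[
\E\,e^{\lambda\|QG_{i,U}\|^2}=\E\,e^{\sqrt{2\lambda}\,\langle Q^\top g,\,G_{i,U}\rangle}\le\E\,e^{\lambda\|Q^\top g\|^2}\le e^{2\lambda|T|}\le e^{|T|/2}.
\]

Let $\rho=16\Lambda\log d$, so that $\lambda\rho=4\log d$. Define
\[
R_i=\max_{|T|\le m}\ \sum_{j\in T}(F_{ij}^2-\rho),
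\]
where the empty set is allowed. Bounding the maximum by a sum over $T$ gives, for large $d$,
\[
\E\,e^{\lambda R_i}\le\sum_{t\ge0}d^t\,e^{t/2}\,d^{-4t}\le1+\frac1d.
\]
Given $H$, the variables $R_1,\dots,R_d$ are independent. Hence $\E\,e^{\lambda\sum_iR_i}\le e$, and $\Pr(\sum_iR_i>\rho m)\le e\,d^{-4m}$. There are at most $(2d)^m$ flat vectors with support size $m$. So with probability $1-o(1)$, every flat $u$ satisfies $\sum_iR_i\le\rho m$.

On this event, split the index set of $j$ into $\lceil d/m\rceil\le2d/m$ blocks of size at most $m$. Each block contributes at most $R_i$ to $\sum_j(F_{ij}^2-\rho)_+$. Therefore $\sum_{i,j}(F_{ij}^2-\rho)_+\le2d\rho$. By Cauchy--Schwarz, for every $\mathcal S$,
\[
\Big(\sum_{(i,j)\in\mathcal S}F_{ij}\Big)^2\le|\mathcal S|\sum_{(i,j)\in\mathcal S}F_{ij}^2\le\rho\,|\mathcal S|\,(|\mathcal S|+2d).
\]
Since $\rho=O(\log^2d)$, combining this with \eqref{eq:flat} proves (ii), after enlarging $C$.
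\end{proof}

\end{document}
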